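\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\A{\mathbb{A}}
\def\bs{\backslash}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\htau}{\widehat\tau}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\sgn}{sgn}

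\begin{document}

\title{On the relative trace formula for reductive subgroups and the continuity of its geometric side}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a coarse relative trace formula for every connected reductive group $G$ over $\Q$ and every connected reductive subgroup $H$ of $G\times G$. This covers any two reductive subgroups of $G$, and in particular all symmetric pairs. Such formulas were previously constructed one family at a time. We also show that the geometric side extends continuously to a weighted $L^1$ space of test functions. No weight is needed for Galois pairs with $G$ semisimple. The main estimate rests on Wakatsuki's idea of moving an auxiliary parameter inside the Weyl polytope.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A relative trace formula integrates the automorphic kernel
\[
K_f(x,y)=\sum_{\gamma\in G(\Q)}f(x^{-1}\gamma y)
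\]
of a reductive group $G$ over a subgroup $H$ of $G\times G$. One side of the formula is organized by the orbits of $H$ on $G$, and the other by the automorphic spectrum. The diagonal subgroup gives Arthur's trace formula, the graph of an automorphism gives the twisted trace formula, and a product $H_1\times H_2$ gives the formulas used to study periods. The integral usually diverges. The first problem of the theory is therefore to modify the kernel so that both expansions converge absolutely.

This problem was solved by Arthur \cite{Art78,Art80} for the diagonal, and the twisted case is treated in \cite{LW13}. For products it has been solved in particular families. Zydor \cite{Zyd20} treated the Jacquet--Rallis case, which was extended to Schwartz functions in \cite{BCZ22}. Chaudouard--Li \cite{CL26} recently treated the symmetric spaces of Guo--Jacquet. There are also general constructions for parts of the problem. Zydor \cite{Zyd22}, extending \cite{JLR99}, regularized the periods of automorphic forms over any reductive subgroup. Levy \cite{Lev01} studied truncated theta integrals for linear representations. Sakellaridis \cite{Sak16} regularized the geometric side for general actions and Schwartz functions, provided that no critical exponents occur. To our knowledge, a modified kernel with convergent geometric and spectral expansions has not been available for general $H$, or even for general symmetric pairs.

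A second problem is to allow test functions that are merely integrable together with their derivatives. Finis--Lapid \cite{FL11,FL16} did this for the geometric side of Arthur's formula. Parab \cite{Par19} and Wakatsuki \cite{Wak26} did it in the twisted case. We know of no such result for a product $H_1\times H_2$.

In this paper we treat both problems for an arbitrary connected reductive subgroup $H\subset G\times G$. The ground field is $\Q$, which includes all number fields by restriction of scalars. We attach to $H$ a finite family of cones, and to these cones a modified kernel $k^T=\sum_\fo k^T_\fo=\sum_\chi k^T_\chi$. Here $\fo$ runs over geometric classes, for instance the fibres of $G(\Q)\to (G/\!/H)(\Q)$, and $\chi$ runs over the cuspidal data of $G$. Let $J^T_\fo(f)$ and $J^T_\chi(f)$ be the integrals of $k^T_\fo$ and $k^T_\chi$ against a unitary automorphic character of $H(\A)$.

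The main results are Theorems~\ref{thm:geom} and~\ref{thm:spec}. For $f\in C_c^\infty(G(\A))$ they give the absolutely convergent identity
\[
\sum_{\fo}J^T_\fo(f)=\sum_\chi J^T_\chi(f),
\]
in which every term is an exponential polynomial in $T$. No condition on the exponents is imposed. The geometric side converges absolutely, and is continuous, on the space of functions whose left and right derivatives are integrable against $\|g\|^\kappa\,dg$, for a constant $\kappa$ depending only on $G$ and $H$. If $G$ is semisimple and $H$ is \emph{balanced} (Definition~\ref{def:bal}), we can take $\kappa=0$. Products of two Galois symmetric subgroups are balanced.

We do not consider fine expansions or the invariance of the distributions, and we do not optimize $\kappa$ in the unbalanced case. In the twisted case the results of \cite{Wak26} remain sharper, since they use only right derivatives and are uniform in the level.

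The analytic part of the proof follows \cite{FL16} in bounding each Bruhat cell by an Abel transform. The decisive step is taken from \cite{Wak26}. For the cell of a Weyl element $w$, the exponent $\rho$ can be moved inside the Weyl polytope in directions fixed by $w$. We use this freedom to prove a pointwise bound in two independent variables, with exponential decay away from the diagonal (Theorem~\ref{thm:cell} and Remark~\ref{rem:compare}). The bound does not involve $H$. The subgroup enters only through alternating sums over cones, which we interpret as Euler characteristics. Truncation by general cones was used before in \cite{Zyd22} and \cite{AK23}.

In \S~\ref{sec:pre} we fix notation and define the kernels. In \S~\ref{sec:cell} we estimate the Bruhat cells. The geometric expansion is treated in \S~\ref{sec:geom} and the spectral expansion in \S~\ref{sec:spec}.

\section{Preliminaries}\label{sec:pre}

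\subsection{Algebraic groups}

Let $\A$ be the adele ring of $\Q$. Let $G$ be a connected reductive $\Q$-group, with Lie algebra $\fg$. We fix the following data.
\begin{itemize}
\item $T_0$ is a maximal split torus, and $P_0=M_0N_0$ is a minimal parabolic subgroup with $M_0\supset T_0$.
\item $\fa$ is the Lie algebra of $T_0(\R)$, $W$ is the Weyl group, and $\Delta$ is the set of simple roots. The half sum of the positive roots, with multiplicities, is $\rho$. We identify $\fa$ with its dual by a $W$-invariant inner product.
\item For $J\subset\Delta$, $P_J=M_JN_J$ is the standard parabolic subgroup whose Levi subgroup has simple roots $J$, and $W_J$ is the Weyl group of $M_J$. We write $\fa^J$ for the span of $J$, $\fa_J$ for its orthogonal complement, and $Y=Y_J+Y^J$ accordingly.
\item For $w\in W$, $I(w)\subset\Delta$ is the support of a reduced word for $w$, and $\dot w\in M_{I(w)}(\Q)$ is a representative. The subgroup $U_w\subset N_0$ has the roots $\beta>0$ with $w\beta<0$.
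\item For $\nu\in\fa$, $P(\nu)=M(\nu)N(\nu)$ is the parabolic subgroup with the roots $\beta$ such that $\beta(\nu)\ge0$.
\item $K\subset G(\A)$ is a maximal compact subgroup admissible relative to $M_0$. We define $a\colon G(\A)\to\fa$ by $a(pe^Yk)=Y$ for $p\in P_0(\A)^1=N_0(\A)M_0(\A)^1$ and $k\in K$.
\item $\|g\|\ge1$ is a height on $G(\A)$. We take it invariant under $K\times K$ and under inversion.
\end{itemize}
For a unipotent group $V$ we give $[V]=V(\Q)\bs V(\A)$ volume one, and we put $\Phi_V(g)=\int_{[V]}\Phi(vg)\,dv$.

We use the following standard facts; see \cite[Ch.~I]{MW95} and \cite[Lemme 3.3.1]{LW13}. The difference $a(gk)-a(g)$ is bounded for $k$ in a compact set, and $\|a(g)\|\ll1+\log\|g\|$. If $\varpi\in\fa^J$ is dominant for $J$, then
\begin{equation}\label{eq:iw}
a(\dot wu)\in\fa^J,\qquad \varpi(a(\dot wu))\le O_\varpi(1)\qquad(w\in W_J,\ u\in U_w(\A)).
\end{equation}
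Finally, $\rho-w\rho$ is a linear combination of the roots in $I(w)$, and all its coefficients are positive.

Let $H\subset G\times G$ be a connected reductive $\Q$-subgroup, with Lie algebra $\fh$. After conjugating $H$, we may assume that a maximal split torus of $H$ lies in $T_0\times T_0$. Its real Lie algebra is a subspace $\fb\subset\fa\times\fa$, and we write $\nu=(\nu_1,\nu_2)$ for $\nu\in\fb$. Fix a minimal parabolic subgroup $Q_0$ of $H$ containing this torus, an admissible maximal compact subgroup $K_H$, and an inner product on $\fb$ invariant under the Weyl group of $H$. We obtain the simple roots $\Delta_H$, the closed dominant chamber $\fb^+$, the half sum $\rho_H$, and the map $b\colon H(\A)\to\fb$ analogous to $a$. For a standard parabolic subgroup $Q$ of $H$, let $\Delta_H^Q$ be the set of simple roots of its Levi subgroup. Write $\fb=\fb_Q\oplus\fb^Q$ and $X=X_Q+X^Q$ as above. We also fix a unitary character $\eta$ of $H(\Q)\bs H(\A)$.

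\begin{definition}\label{def:bal}
We call $H$ \emph{balanced} if
\[
\sum_{\beta\text{ in }\fg\times\fg}|\beta(Y)|=2\sum_{\beta\text{ in }\fh}|\beta(Y)|\qquad(Y\in\fb),
\]
where $\beta$ runs over the weights of $\fb$, with multiplicities.
\end{definition}

Taking the symmetric derivative at $Y$ in the direction $X$, we see that a balanced subgroup satisfies
\begin{equation}\label{eq:bal}
\sum_{\beta\text{ in }\fg\times\fg}\sgn(\beta(Y))\,\beta(X)=2\sum_{\beta\text{ in }\fh}\sgn(\beta(Y))\,\beta(X)\qquad(X,Y\in\fb).
\end{equation}

\begin{example}
If $\fg\times\fg\simeq\fh\oplus\fh$ as a representation of $H$, then $H$ is balanced. This holds for the graph of an automorphism of $G$. It also holds for $H_1\times H_2$ when each $H_i\subset G$ is the fixed group of a Galois involution. For instance, in $\mathrm{SL}_n(E)$ with $E/F$ quadratic, each $H_i$ may be $\mathrm{SL}_n(F)$ or a special unitary group.
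\end{example}

\subsection{Cones}

Put $Z=\{\nu\in\fb^+\mid\nu_1\in W\nu_2\}$. Partition $Z$ according to the pair $(P(\nu_1),P(\nu_2))$, and call the parts \emph{cones}. Given a point of a cone $C$, choose $u_i\in W$ making $u_i^{-1}\nu_i$ dominant. Let $J(C)$ be the set of simple roots vanishing on this dominant vector. Then $C$ consists of all $\nu\in\fb$ such that
\[
u_1^{-1}\nu_1=u_2^{-1}\nu_2,\qquad\alpha(u_1^{-1}\nu_1)=0\ \ (\alpha\in J(C)),\qquad\alpha(u_1^{-1}\nu_1)>0\ \ (\alpha\notin J(C)).
\]
The condition $\nu\in\fb^+$ is automatic here, because every root of $H$ is the restriction of a root of $G\times G$. Thus the cones are finitely many relatively open rational convex polyhedral cones, and their faces are again cones. We write $D\le C$ if $D$ is a face of $C$. The smallest cone is the subspace $D_0=\{\nu\in\fb\mid\nu_1=\nu_2\in\fa_\Delta\}$. We put $n(C)=\dim C-\dim D_0$.

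For $\nu\in C$ with $\nu_1=w\nu_2$, set
\[
P_C=P(\nu_1),\quad N_C=N(\nu_1),\quad G_C=M(\nu_1)\dot w,\quad Q_C=H\cap(P(\nu_1)\times P(\nu_2)).
\]
These depend only on $C$. The group $Q_C$ is a standard parabolic subgroup of $H$, and $C\subset\fb_{Q_C}$.

For $D\le C$, let $C^D$ be the orthogonal projection of $C$ to $D^\perp$. Let $\htau^D_C$ be the characteristic function of
\[
\{X\in\fb\mid\langle X,\nu\rangle\ge0\text{ for all }\nu\in C^D\},
\]
and put $\htau_C=\htau_C^{D_0}$. Let $H(\A)^D=\{h\in H(\A)\mid b(h)\in D^\perp\}$. We give it the measure $e^{-2\rho_H(X)}dp\,dX\,dk$, where $h=pe^Xk$ with $p\in Q_0(\A)^1$, $X\in D^\perp$ and $k\in K_H$. We set $[H]=H(\Q)\bs H(\A)^{D_0}$.

\subsection{Siegel sets and partition formula}

Fix a sufficiently regular $T^*\in\fb^+$. For standard $Q\subset Q'$, let $\tau_Q^{Q'}(X)$ be the characteristic function of the conditions $\alpha(X_Q)>0$ for $\alpha\in\Delta_H^{Q'}\setminus\Delta_H^Q$. By \cite[Lemma 6.4]{Art78},
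\begin{equation}\label{eq:part}
\sum_{Q\subset Q'}\ \sum_{\delta\in Q(\Q)\bs Q'(\Q)}F^Q(\delta h)\,\tau_Q^{Q'}(b(\delta h)-T^*)=1.
\end{equation}
Here $F^Q$ is the characteristic function of the union of the $Q(\Q)$-translates of a truncated Siegel set. The elements of this set have the form $pe^Xk$, where $p$ lies in a fixed compact subset of $Q_0(\A)^1$, $k\in K_H$, and
\begin{equation}\label{eq:siegel}
\|X^Q\|\ll1,\qquad (T^*-X)^Q\in\sum_{\alpha\in\Delta_H^Q}\R_{\ge0}\,\alpha^\vee.
\end{equation}

\subsection{Fr\'echet spaces}

Fix an open compact subgroup $K_0\subset G(\A_f)$ and a real number $\kappa\ge0$. Let $\cC_\kappa(G(\A);K_0)$ be the space of smooth bi-$K_0$-invariant functions for which all the norms
\[
\|f\|_{\kappa,m}=\sum_{D_1,D_2}\int_{G(\A)}|(D_1*f*D_2)(g)|\,\|g\|^\kappa\,dg
\]
are finite. Here $D_1$ and $D_2$ run over a basis of the elements of degree at most $m$ in the universal enveloping algebra. Implied constants may depend on $K_0$ and $\kappa$.

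For a compact set $\Omega=K\Omega K=\Omega^{-1}$ containing $1$, put
\[
f^\Omega(g)=\sup_{k_1,k_2\in\Omega}|f(k_1gk_2)|.
\]
This function is bi-$K$-invariant. Apply the $L^1$ Sobolev inequality in $(k_1,k_2)$ and integrate over $g$. With $m_0=2\dim G$, this gives
\begin{equation}\label{eq:sob}
\int_{G(\A)}f^\Omega(g)\|g\|^\kappa\,dg\ll_\Omega\|f\|_{\kappa,m_0}.
\end{equation}
In particular, $\sum_{\gamma\in G(\Q)}|f(x^{-1}\gamma y)|\ll\|f\|_{0,m_0}$ locally uniformly in $x$ and $y$.

\subsection{Kernel functions}

Let $\cO$ be any partition of $G(\Q)$ with the following two properties.
\begin{enumerate}[(a)]
\item Each class is stable under $\gamma\mapsto h_1^{-1}\gamma h_2$ for $(h_1,h_2)\in H(\Q)$.
\item For every cone $C$, $\gamma\in G_C(\Q)$ and $n\in N_C(\Q)$, the elements $n\gamma$ and $\gamma$ lie in the same class.
\end{enumerate}
The fibres of $G(\Q)\to(G/\!/H)(\Q)$ form such a partition. Indeed, $C$ contains a cocharacter $\nu$, and $\nu_1(t)n\gamma\nu_2(t)^{-1}$ tends to $\gamma$ as $t\to0$.

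For $\fo\in\cO$, $f\in\cC_\kappa(G(\A);K_0)$ and $h=(h_1,h_2)\in H(\A)$, set
\[
K_{C,\fo}(h)=\sum_{\gamma\in G_C(\Q)\cap\fo}\int_{N_C(\A)}f(h_1^{-1}n\gamma h_2)\,dn.
\]
This converges absolutely by \eqref{eq:sob}. It is left invariant under $Q_C(\Q)$ and under the adelic points of the unipotent radical of $Q_C$. Moreover,
\begin{equation}\label{eq:equiv}
K_{C,\fo}(e^\nu h)=e^{2\rho_{P_C}(\nu_1)}K_{C,\fo}(h)\qquad(\nu\in\operatorname{span}C),
\end{equation}
where $2\rho_{P_C}$ is the sum of the roots of $N_C$. For a cone $D$ and $T\in\fb$, define
\begin{equation}\label{eq:kT}
k^T_{D,\fo}(h)=\sum_{C\ge D}(-1)^{n(C)-n(D)}\sum_{\delta\in Q_C(\Q)\bs Q_D(\Q)}\htau^D_C(b(\delta h)-T)\,K_{C,\fo}(\delta h).
\end{equation}
The sum over $\delta$ is finite. Indeed, a vector of $C^D$ is a positive combination of the weights of $Q_C$ relative to $Q_D$, up to a vector of $\fb_{Q_D}$. Each of these weights is bounded above on $b(\delta h)$. So the cutoff bounds each of them below, and \cite[Lemma 5.1]{Art78} applies.

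The \emph{modified kernel} is $k^T_\fo=k^T_{D_0,\fo}$, and we put
\[
J^T_\fo(f)=\int_{[H]}k^T_\fo(h)\eta(h)\,dh.
\]
If $H$ is the graph of an automorphism $\theta$ preserving $P_0$ and $T_0$, the cones correspond to the $\theta$-stable standard parabolic subgroups. Then $k^T_\fo$ is the usual twisted kernel, outside a null set.

\subsection{Two lemmas}

Let $\Eu$ be the Euler characteristic with compact supports of semilinear sets \cite[Ch.~4]{vdD98}. It is additive, it satisfies Fubini's theorem for linear projections, and it equals $(-1)^d$ on a relatively open convex polyhedron of dimension $d$. Write $\xi^+=\{\nu\mid\langle\nu,\xi\rangle\ge0\}$. If a relatively open cone is not contained in $\xi^+$, the part of it outside $\xi^+$ is relatively open and convex of the same dimension. Hence
\begin{equation}\label{eq:euler}
\Eu(C^D\cap\xi^+)=(-1)^{n(C)-n(D)}\,\htau^D_C(\xi).
\end{equation}

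\begin{lemma}\label{lem:euler}
Let $A_0$, $A_1$, $A_2$ be finite sets of linear forms on a Euclidean space $\fv$, and put
\[
Y=\{\nu\in\fv\mid l(\nu)=0\ (l\in A_0),\ \ l(\nu)\ge0\ (l\in A_1),\ \ l(\nu)>0\ (l\in A_2)\}.
\]
If $\xi\in\fv$ and $\Eu(Y\cap\xi^+)\ne0$, then
\[
\|\xi\|\ll\sum_{l\in A_0}|l(\xi)|+\sum_{l\in A_1}\max(0,-l(\xi))+\sum_{l\in A_2}\max(0,l(\xi)).
\]
\end{lemma}
\begin{proof}
Let $\Lambda$ be the closed cone defined by $l=0$ for $l\in A_0$, $l\ge0$ for $l\in A_1$, and $l\le0$ for $l\in A_2$. Let $\nu_0$ be the point of $\Lambda$ nearest to $\xi$. Then $\langle\nu_0,\xi\rangle=\|\nu_0\|^2$.

Suppose that $\nu_0\ne0$, and consider a line $\nu+t\nu_0$. The weak inequalities defining $Y\cap\xi^+$ can only give closed lower bounds for $t$, and the condition $\xi^+$ does give one. The strict inequalities can only give open upper bounds. So the line meets $Y\cap\xi^+$ in the empty set or in an interval $[t_1,t_2)$ with $t_2\le\infty$. These sets have Euler characteristic zero. By Fubini's theorem $\Eu(Y\cap\xi^+)=0$, contrary to the hypothesis.

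Hence $\nu_0=0$, and $\|\xi\|$ is the distance from $\xi$ to $\Lambda$. By Hoffman's inequality \cite{Hof52}, the distance to a polyhedral cone is at most a constant times the total violation of its defining inequalities.
\end{proof}

The second lemma is the usual approximation by the constant term, cf.\ \cite[I.2.10]{MW95}.

\begin{lemma}\label{lem:const}
Let $\alpha\in J\subset\Delta$ and $V=N_{J\setminus\{\alpha\}}\cap M_J$. Fix $N>0$ and a compact set $\Omega\subset G(\A)$. There are finitely many differential operators $D_j$ and a compactly supported probability measure $dv$ on $V(\A)$ such that
\[
|(\Phi-\Phi_V)(e^Xk)|\ll e^{-N\alpha(X)}\sum_j\int|(\Phi*D_j)(ve^Xk)|\,dv
\]
for all smooth $\Phi$ on $V(\Q)\bs G(\A)/K_0$, all $k\in\Omega$, and all $X\in\fa$ on which the roots in $J$ are nonnegative.
\end{lemma}
\begin{proof}
Filter $V$ by $T_0$-stable normal subgroups $V_i$ such that $V_i/V_{i+1}$ is a vector group on which $T_0$ acts by a single root $\beta_i$. Then $\beta_i(X)\ge\alpha(X)$. The difference $\Phi_{V_{i+1}}-\Phi_{V_i}$ is the sum of the nonconstant Fourier coefficients of $\Phi_{V_{i+1}}$ along $[V_i/V_{i+1}]$. At $e^Xk$, the frequencies that occur lie in a lattice depending only on $K_0$ and $\Omega$. A derivative along $V_i/V_{i+1}$ equals $e^{-\beta_i(X)}$ times a right derivative with bounded coefficients. Integrate by parts sufficiently often, and sum over the lattice and over $i$.
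\end{proof}

\section{On the decay of the individual Bruhat cells}\label{sec:cell}

The subgroup $H$ plays no role in this section.

\subsection{Some lemmas}

For a nonnegative bi-$K$-invariant function $\phi$ on $G(\A)$, define the Abel transform
\[
\cA\phi(Y)=e^{-\rho(Y)}\int_{P_0(\A)^1}\phi(pe^Y)\,dp\qquad(Y\in\fa).
\]
Let $\Pi$ be the convex hull of $W\rho$. The next lemma is essentially contained in \cite[\S\S 2, 4]{Wak26}.

\begin{lemma}\label{lem:abel}
\begin{enumerate}[(1)]
\item For $\sigma\in\Pi$ we have $\int_\fa\cA\phi(Y)e^{-\sigma(Y)}dY\le\int_{G(\A)}\phi$.
\item There is $\varepsilon>0$ such that $\rho^J+\mu\in\Pi$ whenever $J\subset\Delta$, $\mu\in\fa_J\cap\fa^\Delta$ and $\|\mu\|\le\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\sigma=\rho$ the two sides in (1) are equal, by the Iwasawa decomposition. The Abel transform is $W$-invariant, so they are equal for all $\sigma\in W\rho$. H\"older's inequality gives (1).

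Let $P$ be a parabolic subgroup with Levi subgroup $M_J$. Then $\rho^J+\rho_P$ is the half sum attached to a minimal parabolic subgroup containing $M_0$, so it lies in $W\rho$. For every nonzero $Y\in\fa_J\cap\fa^\Delta$ some such $P$ has $\rho_P(Y)>0$. Hence the convex hull of the $\rho_P$ is a neighborhood of $0$ in $\fa_J\cap\fa^\Delta$. This proves (2).
\end{proof}

Let $m_w$ be the image of the Haar measure of $U_w(\A)$ under $u\mapsto a(\dot wu)$.

\begin{lemma}\label{lem:count}
For a bounded set $B\subset\fa$ and all $Y\in\fa$, we have $m_w(Y+B)\ll_Be^{-2\rho(Y)}$.
\end{lemma}
\begin{proof}
The quotient $[U_w]$ is compact, and the cosets $P_0(\Q)\dot wu$ with $u\in U_w(\Q)$ are distinct. So, for suitable bounded sets $B'$ and $B''$,
\begin{align*}
m_w(Y+B)&\ll\#\{\gamma\in P_0(\Q)\bs G(\Q)\mid a(\gamma)\in Y+B'\}\\
&\ll\int_{G(\Q)\bs G(\A)}\#\{\gamma\in P_0(\Q)\bs G(\Q)\mid a(\gamma g)\in Y+B''\}\,dg.
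\end{align*}
The second step restricts the integral to a fixed neighborhood of the identity. After unfolding, the last integral is a constant times $\int_{Y+B''}e^{-2\rho}$.
\end{proof}

\subsection{The estimate for a cell}

For $J\subset\Delta$ and $X_1,X_2\in\fa$, put
\[
d_J(X_1,X_2)=\|X_1-X_2\|+\sum_{\alpha\in J}|\alpha(X_1)|.
\]
Set $\kappa^*=\kappa+1$ if $\fa_\Delta=0$, and $\kappa^*=\kappa$ otherwise. For $w\in W_J$, let $B_J(w)=(P_0\dot wP_0\cap M_J)(\Q)$.

\begin{theorem}\label{thm:cell}
There is $c>0$, independent of $\kappa$, with the following property. Let $J\subset\Delta$ and $w\in W_J$, and suppose that $\alpha(X_1)\ge0$ and $\alpha(X_2)\ge0$ for all $\alpha\in J$. Then, for $f\in\cC_\kappa(G(\A);K_0)$,
\[
\sum_{\gamma\in B_J(w)}\int_{N_J(\A)}f^\Omega(e^{-X_1}n\gamma e^{X_2})\,dn\ll_\Omega\|f\|_{\kappa,m_0}\exp\bigl(\rho(X_1+X_2)-c\kappa^*d_{I(w)}(X_1,X_2)\bigr).
\]
\end{theorem}
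\begin{proof}
Denote the left side by $S$, and put $I=I(w)$. Write $\gamma=p\dot wu$ with $p\in(P_0\cap M_J)(\Q)$ and $u\in U_w(\Q)$. Conjugation by $e^{-X_i}$ keeps compact subsets of $(P_0\cap M_J)(\A)^1$ bounded. We may therefore replace both sums by integrals, at the cost of enlarging $\Omega$. With $\phi=f^{\Omega'}$ for a larger $\Omega'$, we obtain
\begin{align*}
S&\ll\int_{U_w(\A)}\int_{P_0(\A)^1}\phi(e^{-X_1}p\dot wue^{X_2})\,dp\,du\\
&=\int_{U_w(\A)}e^{\rho(X_1+a(\dot wue^{X_2}))}\,\cA\phi\bigl(a(\dot wue^{X_2})-X_1\bigr)\,du.
\end{align*}
Conjugate $u$ by $e^{X_2}$. The Jacobian is $e^{(\rho-w^{-1}\rho)(X_2)}$, so
\begin{equation}\label{eq:S}
S\ll e^{\rho(X_1+X_2)}\int_\fa e^{\rho(Y)}\,\cA\phi(Y_0+Y)\,dm_w(Y),\qquad Y_0=wX_2-X_1.
\end{equation}

We now choose the parameter. Let $\mu\in\fa_I$ be the unit vector in the direction of $(X_1-X_2)_I$, or $0$ if this vector vanishes. Put
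\[
\sigma=\rho^I+\varepsilon\mu^\Delta,\qquad\sigma'=c_2\kappa(\rho^I+\mu),
\]
with a small constant $c_2>0$. By Lemma~\ref{lem:abel}~(2), $\sigma\in\Pi$. By \eqref{eq:iw}, on the support of $m_w$ we have $\sigma(Y)=\rho(Y)$ and $\sigma'(Y)\le O(1)$.

Let $\psi(g)=\phi(g)\|g\|^\kappa$. Since $\|a(g)\|\ll1+\log\|g\|$, there is $c_1>0$ such that $\cA\phi(Y)\ll e^{-c_1\kappa\|Y\|}\cA\psi(Y)$. Take $c_2$ so small that $\|\sigma'\|\le c_1\kappa$. On the support of $m_w$ we then have
\[
\cA\phi(Y_0+Y)\ll e^{\sigma'(Y_0+Y)}\cA\psi(Y_0+Y)\ll e^{\sigma'(Y_0)}\cA\psi(Y_0+Y).
\]
Let $\psi'$ be defined like $\psi$, with a still larger compact set. The supremum of $\cA\psi$ on a unit cube is at most a constant times the integral of $\cA\psi'$ over that cube. Cover the support of $m_w$ by unit cubes and apply Lemma~\ref{lem:count}. The integral in \eqref{eq:S} is then
\[
\ll e^{\sigma'(Y_0)}\int_\fa\cA\psi'(Y_0+Y)e^{-\sigma(Y)}dY\ll e^{(\sigma+\sigma')(Y_0)}\|f\|_{\kappa,m_0},
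\]
by Lemma~\ref{lem:abel}~(1) and \eqref{eq:sob}. The vectors $\mu$ and $\mu^\Delta$ are fixed by $w$. Moreover $\mu^\Delta(X_1-X_2)\ge0$, and $\mu^\Delta=\mu$ if $\fa_\Delta=0$. Hence, for some $c_3>0$,
\begin{equation}\label{eq:one}
S\ll\|f\|_{\kappa,m_0}\exp\bigl(\rho(X_1+X_2)-(1+c_2\kappa)\rho^I(X_1-wX_2)-c_3\kappa^*\|(X_1-X_2)_I\|\bigr).
\end{equation}

The sum $S$ is unchanged if we replace $f(g)$ by $f(g^{-1})$, replace $w$ by $w^{-1}$, and interchange $X_1$ and $X_2$. So \eqref{eq:one} also holds with $\rho^I(X_2-w^{-1}X_1)$ in place of $\rho^I(X_1-wX_2)$. The sum of these two quantities is
\[
(\rho-w\rho)(X_1)+(\rho-w^{-1}\rho)(X_2)\gg\sum_{\alpha\in I}\bigl(\alpha(X_1)+\alpha(X_2)\bigr)\gg\|X_1^I\|+\|X_2^I\|.
\]
The geometric mean of the two bounds proves the theorem.
\end{proof}

\begin{remark}\label{rem:compare}
The choice $\sigma=\rho$ of \cite{FL16} suffices when $X_1=X_2$. Wakatsuki \cite{Wak26} needs $X_2=\theta X_1$. He displaces $\rho$ by a vector fixed by $w$, of size about $(1+\|T\|)^{-1}$, so as to keep a sharp rate in $T$. Our $\sigma$ lies in the same slice $\Pi\cap(\rho+\fa_{I(w)})$. Since $X_1$ and $X_2$ are now unrelated, we let $\sigma$ depend on the point $(X_1,X_2)$ and use a displacement of fixed size. This is the only source of decay in $(X_1-X_2)_{I(w)}$ when $\kappa=0$.
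\end{remark}

\section{On the continuity of the coarse geometric expansion}\label{sec:geom}

\subsection{Absolute convergence theorem}

\begin{theorem}\label{thm:geom}
There is $\kappa_0\ge0$, depending only on $G$, $H$ and the height, such that the assertions below hold for all $\kappa\ge\kappa_0$. If $H$ is balanced, they hold for all $\kappa>0$, and also for $\kappa=0$ when the center of $G$ is anisotropic.
\begin{enumerate}[(1)]
\item There are $m$ and $c_0\ge0$ such that, for all $T\in\fb$ and $f\in\cC_\kappa(G(\A);K_0)$,
\[
\sum_{\fo\in\cO}\int_{[H]}|k^T_\fo(h)|\,dh\ll(1+\|T\|)^{\dim\fb}\,e^{c_0\|T\|}\,\|f\|_{\kappa,m}.
\]
If $H$ is balanced, we can take $c_0=0$.
\item There is a finite set $\mathcal E$ of complex linear forms on $\fb$, depending only on $G$, $H$ and $\eta$, such that
\[
J^T_\fo(f)=\sum_{\lambda\in\mathcal E}p_{\fo,\lambda}(T,f)\,e^{\lambda(T)},
\]
where $p_{\fo,\lambda}$ is a polynomial in $T$ of degree at most $\dim\fb$. Its coefficients are linear forms in $f$, and the sum over $\fo$ of their absolute values is $O(\|f\|_{\kappa,m})$. If $H$ is balanced and $\eta$ is trivial on $\exp\fb$, then $J^T_\fo(f)$ is a polynomial.
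\end{enumerate}
\end{theorem}

We deduce this from a statement for the single parameter $T^*$.

\begin{theorem}\label{thm:local}
For $\kappa$ as in Theorem~\ref{thm:geom}, there is $m$ such that every cone $D$ satisfies
\[
\sum_{\fo\in\cO}\int_{Q_D(\Q)\bs H(\A)^D}|k^{T^*}_{D,\fo}(h)|\,dh\ll\|f\|_{\kappa,m}.
\]
\end{theorem}

\subsection{Reduction to standard parabolic subgroups}\label{sec:red}

In this subsection we use only the left invariance properties of the functions $K_C=K_{C,\fo}$. Insert \eqref{eq:part}, with $Q'=Q_C$, into \eqref{eq:kT} and unfold. We see that the integral of $|k^{T^*}_{D,\fo}|$ is at most a constant times
\begin{equation}\label{eq:unfold}
\sum_{Q\subset Q_D}\int\Bigl|\sum_{C\ge D,\ Q_C\supset Q}\epsilon_C\,\tau_Q^{Q_C}(X-T^*)\,K_C(pe^Xk)\Bigr|\,e^{-2\rho_H(X)}\,dp\,dk\,dX.
\end{equation}
Here $p$ and $k$ run over fixed compact sets, $X\in D^\perp$ satisfies \eqref{eq:siegel}, and
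\[
\epsilon_C=(-1)^{n(C)-n(D)}\,\htau^D_C(X-T^*).
\]

Fix $Q$, $X$, $p$ and $k$. Define $Q\subset R\subset Q_D$ by letting $\Delta_H^R\setminus\Delta_H^Q$ consist of the $\alpha\in\Delta_H^{Q_D}\setminus\Delta_H^Q$ with $\alpha((X-T^*)_Q)>0$. Then $\tau_Q^{Q_C}(X-T^*)=1$ exactly when $Q_C\subset R$. By \eqref{eq:siegel},
\begin{equation}\label{eq:signs}
|\alpha(X)|\ll1\ \ (\alpha\in\Delta_H^Q),\quad\ \alpha(X)\ge0\ \ (\alpha\in\Delta_H^R\setminus\Delta_H^Q),\quad\ \alpha(X)\le O(1)\ \ (\alpha\in\Delta_H^{Q_D}\setminus\Delta_H^R).
\end{equation}
Let $\cF$ be the set of cones $C\ge D$ with $Q\subset Q_C\subset R$. For $C\in\cF$, the function $K_C$ is left invariant under the adelic unipotent radical of $R$. By \eqref{eq:signs}, the Levi component of $p$ with respect to $R$ stays bounded after conjugation by $e^{-X}$. Hence $K_C(pe^Xk)=K_C(e^Xk')$, where $k'$ lies in a fixed compact set and does not depend on $C\in\cF$.

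Fix $\nu_D\in D$ and a regular vector $\zeta\in\fa$. For $\nu\in D^\perp$, write $\nu^t=\nu_D+t\nu$. For $C\ge D$, we have $\nu\in C^D$ if and only if $\nu^t\in C$ for all small $t>0$. For $\nu\in C^D$ and $i=1,2$, let $u_i\in W$ be the unique element such that
\[
u_i^{-1}(\nu^t_i+t^2X_i+t^3\zeta)
\]
is dominant for all small $t>0$. The pair $u=(u_1,u_2)$ depends only on $C$ and $X$. This divides $\cF$ into subsets $\cF_u$.

Fix $u$ with $\cF_u\neq\emptyset$, and write $X_i'=u_i^{-1}X_i$ and $\nu_i'=u_i^{-1}\nu_i$. For $C\in\cF_u$ and $J=J(C)$, we have
\begin{equation}\label{eq:std}
G_C=\dot u_1M_J\dot u_2^{-1},\qquad N_C=\dot u_1N_J\dot u_1^{-1},\qquad\alpha(X_1'),\ \alpha(X_2')\ge0\quad(\alpha\in J).
\end{equation}
Put
\[
x=\dot u_1^{-1}e^{X_1}k_1'\in e^{X_1'}\Omega,\qquad y=\dot u_2^{-1}e^{X_2}k_2'\in e^{X_2'}\Omega,
\]
where $\Omega$ is a fixed compact set. For $J\subset\Delta$, let
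\[
e_u(J)=\sum_{C\in\cF_u,\ J(C)\supset J}\epsilon_C.
\]
These integers are bounded.

\begin{proposition}\label{prop:red}
\begin{enumerate}[(1)]
\item If some $C\in\cF_u$ has $J(C)\supset J$, then among these cones there is one whose set $J(C)$ is contained in all the others.
\item There is a constant $C_1$, depending only on the fixed data, such that $e_u(J)\ne0$ implies $\|X\|\le C_1(1+d_J(X_1',X_2'))$.
\item If $H$ is balanced, then $\rho(X_1'+X_2')=2\rho_H(X)+O(1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that some $C\in\cF_u$ has $J(C)\supset J$, and let $Y$ be the union of the $C^D$ over all such $C$. Then $J\subset J(D)$, and $Y$ is the set of $\nu\in D^\perp$ satisfying the following conditions.
\begin{enumerate}[(i)]
\item $\alpha(\nu)=0$ for $\alpha\in\Delta_H^Q$, $\alpha(\nu)\ge0$ for $\alpha\in\Delta_H^R\setminus\Delta_H^Q$, and $\alpha(\nu)>0$ for $\alpha\in\Delta_H^{Q_D}\setminus\Delta_H^R$.
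\item For $\alpha\in J(D)$ and $i=1,2$, we have $\alpha(\nu_i')\ge0$ if the pair $(\alpha(X_i'),\alpha(u_i^{-1}\zeta))$ is lexicographically positive, and $\alpha(\nu_i')>0$ otherwise.
\item $\nu_1'=\nu_2'$, and $\alpha(\nu_1')=0$ for $\alpha\in J$.
\end{enumerate}
In particular $Y$ is convex. The roots in $J(D)$ are nonnegative on $\nu_1'$ throughout $Y$. If one of them vanishes at a relative interior point of $Y$, it therefore vanishes on all of $Y$. This proves (1).

Let $\xi$ be the projection of $X-T^*$ to $D^\perp$, so that $\xi=X+O(1)$. By \eqref{eq:euler}, $e_u(J)=\Eu(Y\cap\xi^+)$. We apply Lemma~\ref{lem:euler}; only finitely many systems of forms occur. The forms in (i) contribute $O(1)$, by \eqref{eq:signs}. In (ii), a weak inequality occurs only if $\alpha(X_i')\ge0$, and a strict one only if $\alpha(X_i')\le0$. So these forms also contribute $O(1)$. The forms in (iii) contribute $O(1+d_J(X_1',X_2'))$. This proves (2).

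For (3), take $C\in\cF_u$ and $\nu\in C^D$. Apply \eqref{eq:bal} with $Y=\nu^t+t^2X$ and $t$ small. A weight that vanishes on $Y$ also vanishes on $X$. So the left side is $4\rho(X_1'+X_2')$. If $\beta$ is a positive root of $H$ with $\beta(Y)\le0$, then $\beta$ is a root of the Levi subgroup of $Q_C\subset R$, and $\beta(X)\le0$. Then $\beta(X)=O(1)$ by \eqref{eq:signs}. So the right side is $8\rho_H(X)+O(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

We keep the notation of \S~\ref{sec:red}, and transport the classes by $\gamma\mapsto\dot u_1^{-1}\gamma\dot u_2$. By \eqref{eq:std} and the Bruhat decomposition, for $C\in\cF_u$ and $J=J(C)$,
\[
K_{C,\fo}(e^Xk')=\sum_{w\in W_J}\ \sum_{\gamma\in B_J(w)\cap\fo}\int_{N_J(\A)}f(x^{-1}n\gamma y)\,dn.
\]
For each $w$ that occurs, let $S=S_w$ be the smallest of the sets $J(C)\supset I(w)$ with $C\in\cF_u$. It exists by Proposition~\ref{prop:red}~(1). For $J\supset S$ we have
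\[
B_J(w)=(N_S\cap M_J)(\Q)\,B_S(w),
\]
with uniqueness of expression. Since $S$ comes from a cone, property (b) of $\cO$ shows that the class of an element is the class of its component in $B_S(w)$.

For $\gamma\in B_S(w)$, put
\[
\Phi_\gamma(g)=\sum_{n\in N_S(\Q)}f(g^{-1}n\gamma y).
\]
The contribution of $w$ to $K_{C,\fo}$ is then $\sum_{\gamma\in B_S(w)\cap\fo}(\Phi_\gamma)_{N_J}(x)$. For $\alpha\in\Delta\setminus S$, let $E_\alpha$ be the operator $\Phi\mapsto\Phi_{N_{\Delta\setminus\{\alpha\}}}$. These operators are commuting projections, and $\prod_{\alpha\notin J}E_\alpha$ is the constant term along $N_J$. Hence
\[
(\Phi_\gamma)_{N_J}=\sum_{I\subset J\setminus S}\Phi_{\gamma,I},\qquad\Phi_{\gamma,I}=\prod_{\alpha\in I}(1-E_\alpha)\,(\Phi_\gamma)_{N_{S\cup I}}.
\]
The function $\Phi_{\gamma,I}$ does not depend on $C$. Summing over $C$, we obtain
\begin{equation}\label{eq:pieces}
\sum_{\fo}\Bigl|\sum_{C\in\cF_u}\epsilon_CK_{C,\fo}(e^Xk')\Bigr|\le\sum_w\sum_{I\subset\Delta\setminus S_w}|e_u(I(w)\cup I)|\sum_{\gamma\in B_{S_w}(w)}|\Phi_{\gamma,I}(x)|.
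\end{equation}

Consider a pair $(w,I)$ with $e_u(I(w)\cup I)\ne0$, and put $J=S_w\cup I$. Then $J\subset J(C)$ for some $C\in\cF_u$. By \eqref{eq:std}, the roots in $J$ are nonnegative on $X_1'$ and $X_2'$. If $I\ne\emptyset$, apply Lemma~\ref{lem:const} to the factor $1-E_\alpha$ for which $\alpha(X_1')$ is largest. The remaining factors are differences of averages over compact subsets of $(N_S\cap M_J)(\A)$. These subsets stay bounded after conjugation by $e^{-X_1'}$. Thus, for every $N$, there are finitely many left derivatives $f_j$ of $f$ and a compact set $\Omega'$ such that
\[
|\Phi_{\gamma,I}(x)|\ll e^{-N\sum_{\alpha\in I}\alpha(X_1')}\sum_j\ \sum_{n'\in(N_S\cap M_J)(\Q)}\int_{N_J(\A)}f_j^{\Omega'}(e^{-X_1'}nn'\gamma e^{X_2'})\,dn.
\]
For $I=\emptyset$ this bound is immediate. Take $N\ge c\kappa^*$, sum over $\gamma$, and apply Theorem~\ref{thm:cell}. Write $d=d_{I(w)\cup I}(X_1',X_2')$. The contribution of $(w,I)$ to the integrand of \eqref{eq:unfold}, summed over $\fo$, is
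\begin{equation}\label{eq:final}
\ll\|f\|_{\kappa,m}\exp\bigl(\rho(X_1'+X_2')-2\rho_H(X)-c\kappa^*d\bigr).
\end{equation}
By Proposition~\ref{prop:red}~(2), we have $d\ge\|X\|/C_1-1$.

In general $\rho(X_1'+X_2')-2\rho_H(X)\le C_2\|X\|$ for a constant $C_2$. So \eqref{eq:final} decays exponentially in $\|X\|$ once $c\kappa>C_1C_2$, and this determines $\kappa_0$. If $H$ is balanced, Proposition~\ref{prop:red}~(3) gives exponential decay as soon as $\kappa^*>0$. Integration over $X$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:geom}}\label{sec:poly}

We adapt the argument of \cite[\S2]{Art81} to our cones, cf.\ \cite{Zyd22}. For $E\le D$, let $\tau_D^E(X)=1$ if the projection of $X$ to the span of $D^E$ lies in $D^E$, and let it be $0$ otherwise. Outside finitely many hyperplanes, we have
\begin{equation}\label{eq:lang}
\sum_{D\colon E\le D\le C}(-1)^{n(C)-n(D)}\,\tau^E_D(X)\,\htau^D_C(X)=\begin{cases}1&\text{if }C=E,\\0&\text{if }C>E.\end{cases}
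\end{equation}
To see this, sum the left side over all cones $C'$ with $E\le C'\le C$, in place of $C$. By \eqref{eq:euler}, the result is $\sum_D\tau^E_D(X)\Eu(\overline{C^D}\cap X^+)$. A closed pointed cone has Euler characteristic $1$ if it is $\{0\}$, and $0$ otherwise. So the result equals $\sum_D\tau_D^E(X)\htau^D_C(-X)$. This sum is $1$, because a term is nonzero exactly when the point of $\overline{C^E}$ nearest to $X$ lies in $D^E$. Now \eqref{eq:lang} follows by induction on $C$.

Let $\fv_D$ be the span of $D^{D_0}$. For $X,U\in\fb$, put
\[
\Gamma_D(X,U)=\sum_{E\le D}(-1)^{n(E)}\,\tau_D^E(X)\,\htau_E(X-U).
\]
This depends only on the projections of $X$ and $U$ to $\fv_D$. By \eqref{eq:lang}, for generic $X$,
\begin{equation}\label{eq:gamma}
\htau_C(X-U)=\sum_{D\le C}(-1)^{n(D)}\,\htau^D_C(X)\,\Gamma_D(X,U).
\end{equation}

\begin{lemma}\label{lem:gamma}
On $\fv_D$, the function $\Gamma_D(\cdot,U)$ is supported in $\|X\|\ll\|U\|$. For a complex linear form $\lambda$ on $\fv_D$, we have
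\[
\int_{\fv_D}\Gamma_D(X,U)e^{\lambda(X)}dX=\sum_{E\le D}q_E(U)\,e^{\lambda(U_E)},
\]
where $U_E$ is the projection of $U$ to $\fv_E$ and $q_E$ is a polynomial of degree at most $n(D)$.
\end{lemma}
\begin{proof}
We may assume $X,U\in\fv_D$. Let $l$ run over the linear forms defining the facets of $D^{D_0}$. We have $\tau_D^E(X)=1$ exactly when $l(X)>0$ for every $l$ vanishing on $E^{D_0}$. The union of the corresponding faces is
\[
Y=\{\nu\in\fv_D\mid l(\nu)\ge0\text{ if }l(X)>0,\quad l(\nu)>0\text{ if }l(X)\le0\}.
\]
By \eqref{eq:euler}, $\Gamma_D(X,U)=\Eu(Y\cap(X-U)^+)$. Lemma~\ref{lem:euler} gives $\|X-U\|\ll\|U\|$ on the support.

Up to sign and a null set, the term of $E$ is a sum of characteristic functions of simplicial cones translated by $U_E$. Apply to $\Gamma_D$ the product of the derivatives along all edges of all these cones. Each term becomes a derivative of the Dirac measure at $U_E$. Since $\Gamma_D$ has compact support, we may take Laplace transforms. For generic $\lambda$, the integral is therefore $\sum_Er_E(\lambda)e^{\lambda(U_E)}$, where $r_E$ is a linear combination of reciprocals of products of $n(D)$ linear forms. The integral is entire in $\lambda$. For arbitrary $\lambda$, take the constant Laurent coefficient along a generic line through $\lambda$.
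\end{proof}

Put $U=T-T^*$. Inserting \eqref{eq:gamma} into \eqref{eq:kT} gives, for almost all $h$,
\[
k^T_\fo(h)=\sum_D\ \sum_{\delta\in Q_D(\Q)\bs H(\Q)}\Gamma_D(b(\delta h)-T^*,U)\,k^{T^*}_{D,\fo}(\delta h).
\]
Define a linear form $\lambda_D$ on $\fv_D$ by
\[
e^{\lambda_D(\nu)}=e^{2\rho_{P_D}(\nu_1)-2\rho_H(\nu)}\,\eta(e^\nu).
\]
Unfold the sum over $\delta$, and write $h=e^\nu h'$ with $\nu\in\fv_D$ and $h'\in H(\A)^D$. Using \eqref{eq:equiv}, we obtain
\begin{equation}\label{eq:JT}
J^T_\fo(f)=\sum_D\int_{\fv_D}\Gamma_D(\nu-T^*,U)\,e^{\lambda_D(\nu)}\,d\nu\cdot\int_{Q_D(\Q)\bs H(\A)^D}k^{T^*}_{D,\fo}(h')\,\eta(h')\,dh'.
\end{equation}
The same computation with absolute values bounds $\int_{[H]}|k_\fo^T|$. By Theorem~\ref{thm:local} and Lemma~\ref{lem:gamma}, it justifies \eqref{eq:JT} and proves the estimate in (1). Assertion (2) follows from \eqref{eq:JT} and the same two results.

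Finally, suppose that $H$ is balanced. Apply \eqref{eq:bal} with $Y\in D$ and $X=\nu\in\fv_D$. This gives $\rho_{P_D}(\nu_1)=\rho_H(\nu)$, so $e^{\lambda_D(\nu)}=\eta(e^\nu)$. The assertions about the balanced case follow. \qed

\section{On the convergence of the coarse spectral expansion}\label{sec:spec}

\subsection{Statement of the theorem}

In this section $f\in C_c^\infty(G(\A))$. For a parabolic subgroup $P=MN$ containing $M_0$, let
\[
K_P(x,y)=\sum_{\gamma\in M(\Q)}\int_{N(\A)}f(x^{-1}n\gamma y)\,dn=\sum_\chi K_{P,\chi}(x,y)
\]
be the decomposition according to the cuspidal data $\chi$ of $G$. The kernel $K_{P,\chi}$ is left invariant under $M(\Q)N(\A)$ in each variable, and it is compatible with conjugation of $P$ by the elements $\dot w$. Under simultaneous left translation by the connected real split center of $M$, it transforms by the modulus character. Its derivatives are the kernels of the derivatives of $f$. Interchanging $x$ and $y$ and conjugating replaces $f(g)$ by $\overline{f(g^{-1})}$.

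We use three further properties, for which we refer to \cite[\S4]{Art78} and \cite[\S2]{Art80}. We write $K_{J,\chi}=K_{P_J,\chi}$.
\begin{enumerate}[(S1)]
\item There is $A>0$, independent of $f$, such that $\sum_\chi|K_{J,\chi}(x,y)|\ll_f\|x\|^A\|y\|^A$.
\item $K_{J,\chi}(x,y)=0$ for all $\chi$ unless $\|(a(x)-a(y))_J\|\ll_f1$.
\item For $J\subset J'$, we have $\int_{[N_J]}K_{J',\chi}(nx,y)\,dn=\sum_{\delta\in P_J(\Q)\bs P_{J'}(\Q)}K_{J,\chi}(x,\delta y)$.
\end{enumerate}
The last two hold because the decomposition by cuspidal data commutes with multiplication by functions of $a(x)_J$ and with constant terms.

For a cone $C$ with $G_C=M(\nu_1)\dot w$, put $K_{C,\chi}(h)=K_{P_C,\chi}(h_1,\dot wh_2)$. This function has the same invariance properties as $K_{C,\fo}$, and it satisfies \eqref{eq:equiv}. Define $k^T_{D,\chi}$, $k^T_\chi$ and $J_\chi^T(f)$ by replacing $\fo$ with $\chi$ in \eqref{eq:kT} and in the definitions following it.

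\begin{theorem}\label{thm:spec}
For $f\in C_c^\infty(G(\A))$ and $T\in\fb$, we have $\sum_\chi\int_{[H]}|k^T_\chi(h)|\,dh<\infty$ and
\[
\sum_{\fo\in\cO}J^T_\fo(f)=\sum_\chi J^T_\chi(f).
\]
Each $J^T_\chi(f)$ is an exponential polynomial of the form described in Theorem~\ref{thm:geom}~(2). The identity also holds for each coefficient, with both sums absolutely convergent.
\end{theorem}

\subsection{Alternating sums of kernels}

For $J\subset\Delta$, put $K^\flat_{J,\chi}=\sum_{I\subset J}(-1)^{|J\setminus I|}K_{I,\chi}$. Then $K_{J,\chi}=\sum_{I\subset J}K^\flat_{I,\chi}$.

\begin{lemma}\label{lem:spec}
There is $A'>0$ with the following property. Let $x\in e^{X_1}\Omega$ and $y\in e^{X_2}\Omega$, and suppose that the roots in $J$ are nonnegative on $X_1$ and $X_2$. Then, for every $N$,
\[
\sum_\chi|K^\flat_{J,\chi}(x,y)|\ll_{f,N,\Omega}\exp\bigl(A'(\|X_1\|+\|X_2\|)-Nd_J(X_1,X_2)\bigr).
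\]
\end{lemma}
\begin{proof}
By (S2) we may assume that $\|(X_1-X_2)_J\|\ll1$. Then $d_J(X_1,X_2)\ll1+r$, where $r=\max(\|X_1^J\|,\|X_2^J\|)$. It suffices to gain a factor $e^{-Nr}$ for every $N$. By symmetry we may assume that $r=\|X_1^J\|$, and by (S1) that $r$ is large.

Let $(\varpi_\alpha)_{\alpha\in J}$ be the basis of $\fa^J$ dual to $J$. If $w\in W_J$ and $\alpha\in I(w)$, then $\varpi_\alpha-w^{-1}\varpi_\alpha$ is a nonnegative combination of $J$ in which $\alpha$ occurs. So \eqref{eq:iw} and the Bruhat decomposition give a constant $c_4>0$ such that
\begin{equation}\label{eq:drop}
\varpi_\alpha(a(\delta y))\le\varpi_\alpha(X_2)-c_4\alpha(X_2)+O(1)\qquad\bigl(\delta\in M_J(\Q)\setminus P_{J\setminus\{\alpha\}}(\Q)\bigr).
\end{equation}
Put $t_\alpha=\varpi_\alpha(X_1-X_2)+c_4\alpha(X_2)$. Since $\|X_1^J\|\ge\|X_2^J\|$, we have
\[
\sum_{\alpha\in J}\alpha(X_1)t_\alpha\ge\tfrac12\|X_1^J-X_2^J\|^2+c_4\sum_{\alpha\in J}\alpha(X_1)\alpha(X_2)\gg r^2.
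\]
The last inequality holds by homogeneity, because the middle expression vanishes on pairs of dominant vectors only when $X_1^J=X_2^J=0$. Both $\alpha(X_1)$ and $t_\alpha$ are $O(r)$, and $\alpha(X_1)\ge0$. Hence there is $\alpha\in J$ with $\alpha(X_1)\gg r$ and $t_\alpha\gg r$.

Group the terms of $K^\flat_{J,\chi}$ into pairs $I$ and $I'=I\cup\{\alpha\}$, where $\alpha\notin I$. By (S3),
\[
K_{I',\chi}(x,y)-K_{I,\chi}(x,y)=\Bigl(K_{I',\chi}(x,y)-\int_{[N_I]}K_{I',\chi}(nx,y)\,dn\Bigr)+\sum_{\delta\ne1}K_{I,\chi}(x,\delta y),
\]
where $\delta$ runs over the nontrivial cosets in $P_I(\Q)\bs P_{I'}(\Q)$. These have representatives in $M_{I'}(\Q)$. We have $\varpi_\alpha\in\fa_I$, and $\varpi_\alpha(a(x)-a(\delta y))\ge t_\alpha-O(1)$ by \eqref{eq:drop}. So the last sum vanishes for large $r$, by (S2). To the term in parentheses we apply Lemma~\ref{lem:const}, and then (S1) for the derivatives of $f$. Its sum over $\chi$ is $O(e^{A'(\|X_1\|+\|X_2\|)-N\alpha(X_1)})$ for every $N$, with $A'$ independent of $N$.
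\end{proof}

\subsection{Proof of Theorem \ref{thm:spec}}

The reduction of \S~\ref{sec:red} applies to $K_{C,\chi}$. For $C\in\cF_u$, \eqref{eq:std} gives $K_{C,\chi}(e^Xk')=K_{J(C),\chi}(x,y)$. Hence
\[
\sum_{C\in\cF_u}\epsilon_CK_{C,\chi}(e^Xk')=\sum_{J\subset\Delta}e_u(J)\,K^\flat_{J,\chi}(x,y).
\]
Suppose that $e_u(J)\ne0$. Then Lemma~\ref{lem:spec} applies, by \eqref{eq:std}, and Proposition~\ref{prop:red}~(2) gives $d_J(X_1',X_2')\ge\|X\|/C_1-1$. Taking $N$ large, we see that the integrand of \eqref{eq:unfold}, summed over $\chi$, decays exponentially in $\|X\|$. Thus
\[
\sum_\chi\int_{Q_D(\Q)\bs H(\A)^D}|k^{T^*}_{D,\chi}(h)|\,dh<\infty
\]
for every cone $D$. The argument of \S~\ref{sec:poly} now gives absolute convergence for all $T$, together with \eqref{eq:JT} for $\chi$ in place of $\fo$.

For each cone $C$ we have $\sum_\fo K_{C,\fo}=\sum_\chi K_{C,\chi}$, and the sum over $\delta$ in \eqref{eq:kT} is finite. So $\sum_\fo k^T_\fo=\sum_\chi k^T_\chi$ pointwise. Integrating against $\eta$ gives the identity. By \eqref{eq:JT}, the coefficients of $J^T_\fo(f)$ and $J_\chi^T(f)$ are fixed linear combinations of integrals that are absolutely summable over $\fo$ and over $\chi$. The identity therefore holds coefficient by coefficient. \qed

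\end{document}
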